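# Commuting interval maps with no common periodic point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct two commuting continuous maps of $[0,1]$ onto itself that have no common periodic point. This settles the common periodic point problem, which remained open after Boyce and Huneke disproved the common fixed point conjecture in 1967. The maps can have any prescribed modulus of continuity weaker than Lipschitz, whereas by a theorem of Schwartz neither can be $C^1$. It follows that $\mathbb Z^2$ acts on a chainable continuum with no finite orbit. We also answer a question of Dirbák, Hric, Maličký, Snoha and Špitalský: an infinite nowhere dense minimal set of two commuting maps that meets a free interval need not be a cantoroid.

## 1. Introduction

Throughout, $I=[0,1]$, maps are continuous, and $fg$ means $f\circ g$. A *minimal set* of commuting maps $f,g$ is a nonempty closed set, invariant under both, that has no proper subset with these properties. A *free interval* in a space is an open subset homeomorphic to $(0,1)$.

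Dirbák, Hric, Maličký, Snoha and Špitalský [6] described the minimal sets of abelian semigroup actions that meet a free interval. On $I$ itself their results leave two possibilities: finite sets and Cantor sets. A single map of $I$ always has a finite minimal set, since it has a fixed point. Whether two commuting maps must have one is equivalent to an old question.

> **The common periodic point problem.** If $f,g\colon I\to I$ commute, must some point be periodic for both?

### Previous results

In the 1950s Dyer, Shields and Dubins asked whether commuting maps of $I$ have a common *fixed* point. Boyce [4] and Huneke [9] found counterexamples in 1967.

For periodic points there are positive results under extra hypotheses.

- Schwartz [13] proved in 1965 that if $f$ is $C^1$, then some fixed point of $f$ is periodic for $g$.
- If some iterate of $f$ has only finitely many fixed points, then $g$ preserves this finite set, and there is a common periodic point.
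- If every periodic point of $f$ is fixed, then there is a common fixed point; see [5, 11].

The general problem is stated as open in [1] and studied in [15]; see also the introduction of [2]. To my knowledge it has remained open until now.

### New results

**Theorem 1.** *Let $\omega\colon(0,1]\to(0,\infty)$ be nondecreasing, with $\omega(t)/t\to\infty$ as $t\to0$. There is a continuous surjection $f\colon I\to I$ such that, with $g(x)=1-f(1-x)$:*

1. *$fg=gf$;*
2. *no nonempty finite set is invariant under both $f$ and $g$, so $f$ and $g$ have no common periodic point;*
3. *there is a constant $A$ with $|f(x)-f(y)|\le A\,\omega(|x-y|)$ for all $x\ne y$.*

For example, both maps can be Hölder continuous with every exponent less than $1$. The construction also gives, for each $k$, Lipschitz commuting maps with no nonempty invariant set of fewer than $2^k$ points. I do not know whether a pair with no common periodic point can be Lipschitz.

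**Corollary 2.**

1. *Every compact Hausdorff space that contains an arc has two commuting self-maps all of whose minimal sets are Cantor sets. In particular this holds for every compact Hausdorff space with a free interval.*
2. *There is a chainable continuum on which $\mathbb Z^2$ acts by homeomorphisms with no finite orbit.*

The corresponding statements with only "no common fixed point" are due to Huneke and Glover [10] and to Boroński [3], and we use their reductions. Part 2 contrasts with two positive results. Every self-map of a chainable continuum has a fixed point [8]. Every action of a countable amenable group on a uniquely arcwise connected continuum has an orbit of at most two points [14].

Our second theorem concerns the trichotomy in [6, Theorem D]. Let an abelian semigroup act on a compact Hausdorff space, and let $M$ be a minimal set meeting a free interval $J$. Then exactly one of the following holds:

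1. $M$ is finite;
2. $M$ is a disjoint union of finitely many circles;
3. $M$ is nowhere dense, and $\overline{\operatorname{conv}(M\cap J)}$ is an arc or a circle that meets $M$ in a Cantor set.

For a single map of a compact metric space, $M$ is a *cantoroid* in the third case [7, Theorem B]. This means that it has no isolated points and that its one-point components are dense. The last section of [6] leaves open whether the same holds for abelian semigroups. It fails already for two generators.

**Theorem 3.** *There are a Peano continuum $X\subset\mathbb R^3$ with a free interval $J$, two commuting self-maps of $X$, and a minimal set $M$ meeting $J$, such that $M$ falls under the third case of the trichotomy and is not a cantoroid.*

### The idea of Theorem 1

The overall layout is modelled on Huneke's example [9]. On the left third of $I$, the map $g$ has full branches, and $f$ is obtained by lifting $fg$ through these branches. On the right third the roles are exchanged. Any finite orbit is then trapped in one of the two outer thirds. On the left third $g$ acts as a shift of addresses, while $f$ changes each letter of an address separately.

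With a fixed finite alphabet, this always produces common periodic points. We let the alphabet grow with the position of the letter, and let $f$ act on successive letters as adding machines of unbounded order. A shift must now pass from larger alphabets to smaller ones. We do this continuously by digit-forgetting maps like the coordinate functions of Peano's curve [12]. The main point is that these maps can be made to intertwine the whole construction (Lemma 7).

The proof of Theorem 1, in Sections 2–5, uses none of the results cited above.

## 2. The construction

Put
$$L=[0,\tfrac13],\qquad C=[\tfrac13,\tfrac23],\qquad R=[\tfrac23,1].$$
Fix integers $0\le k_1\le k_2\le\cdots$, and set
$$N_n=3^{k_n},\qquad q_n=N_{n+1}/N_n .$$
All $N_n$ and $q_n$ are odd integers.

### Cells

The *cells of level $n$* are the intervals
$$I_{n,a}=\Big[\frac a{3N_n},\frac{a+1}{3N_n}\Big],\qquad 0\le a<3N_n .$$
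Such a cell lies in $L$ if $a<N_n$, in $C$ if $N_n\le a<2N_n$, and in $R$ if $a\ge 2N_n$. We parametrize the cells with alternating orientations:
$$e_{n,a}\colon I\to I_{n,a},\qquad
e_{n,a}(t)=\begin{cases}(a+t)/(3N_n),&a\text{ even},\\ (a+1-t)/(3N_n),&a\text{ odd}.\end{cases}$$
Each $e_{n,a}$ contracts distances by a factor of at least $3$.

Let $\varepsilon(v)\in\{0,1\}$ be the residue of $v$ modulo $2$. Then
$$e_{n,a}(\varepsilon(v))=\frac v{3N_n}\qquad\text{for }v\in\{a,a+1\}.\tag{1}$$
Thus a common endpoint of two cells has the same parameter in both.

Direct substitution gives the following identities, whenever the indices are in range:
$$\begin{aligned}
1-e_{n,a}(t)&=e_{n,\,3N_n-1-a}(1-t),\\
\tfrac23-e_{n,a}(t)&=e_{n,\,2N_n-1-a}(t),\\
\tfrac43-e_{n,a}(t)&=e_{n,\,4N_n-1-a}(t).
\end{aligned}\tag{2}$$

For an index $a$ of level $n+1$, write $\bar a=\lfloor a/q_n\rfloor$. Then $I_{n+1,a}\subset I_{n,\bar a}$, and for each integer $c$,
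$$\overline{cN_{n+1}-1-a}=cN_n-1-\bar a .\tag{3}$$

### Adding machines

Write each $a\in\{0,\dots,N_n-1\}$ as a word of $k_n$ ternary digits, with the most significant digit first. Let $D_n$ be the set of those $a$ whose digits all lie in $\{0,2\}$. It consists of $2^{k_n}$ even numbers and contains $N_n-1$.

**Lemma 4.** *There are functions $\sigma_n\colon\{0,\dots,N_n-1\}\to D_n$ such that:*

- (a) *$\sigma_n$ permutes $D_n$ in a single cycle;*
- (b) *$\sigma_n(v-1)=\sigma_n(v)$ for every even $v$ with $0<v<N_n$;*
- (c) *$\overline{\sigma_{n+1}(a)}=\sigma_n(\bar a)$ for $0\le a<N_{n+1}$.*

*Proof.* Define $\tau_n\colon D_n\to D_n$ on words by
$$2\cdots2\,0\,w\ \mapsto\ 0\cdots0\,2\,w,\qquad 2\cdots2\ \mapsto\ 0\cdots0,$$
where the initial run of $2$'s may be empty. This is binary addition of one with carry to the right, so it is a single cycle.

Let $a^+$ be the least element of $D_n$ that is at least $a$, and put $\sigma_n(a)=\tau_n(a^+)$. Then (a) is clear. If $v$ is even, then $v-1\notin D_n$, so $(v-1)^+=v^+$. This gives (b).

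For $a\notin D_n$, the word $a^+$ is obtained by changing the first digit $1$ to $2$ and all later digits to $0$. Hence both $a\mapsto a^+$ and the adding machines commute with deleting final digits. The operation $a\mapsto\bar a$ deletes the last $k_{n+1}-k_n$ digits, so (c) follows. ∎

### The maps $r_n$

In the next two lemmas we use the complete metric
$$d\big((\phi_n),(\psi_n)\big)=\sup_n\|\phi_n-\psi_n\|_\infty$$
on sequences of maps $I\to I$.

**Lemma 5.** *There is a unique sequence of maps $r_n\colon I\to I$, each fixing $0$ and $1$, such that*
$$r_n(e_{n+1,a}(t))=e_{n,\bar a}(r_{n+1}(t))\qquad(0\le a<3N_{n+1},\ t\in I).\tag{4}$$
*The map $r_n$ sends each cell of level $n$ into itself. Moreover,*
$$r_n(1-x)=1-r_n(x)\quad(x\in I),\qquad r_n(\tfrac23-x)=\tfrac23-r_n(x)\quad(x\in C).\tag{5}$$

*Proof.* Given maps $\phi_n$ fixing $0$ and $1$, put
$$\phi_n'(e_{n+1,a}(t))=e_{n,\bar a}(\phi_{n+1}(t)).$$
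At the common endpoint of $I_{n+1,v-1}$ and $I_{n+1,v}$, this prescribes the two values $e_{n,\overline{v-1}}(\varepsilon(v))$ and $e_{n,\bar v}(\varepsilon(v))$. They agree if $\overline{v-1}=\bar v$. Otherwise $v=q_n\bar v$, so $\varepsilon(v)=\varepsilon(\bar v)$, and both values equal $\bar v/(3N_n)$ by (1).

Thus $\phi_n'$ is well defined and continuous, and it fixes $0$ and $1$. The operator $(\phi_n)\mapsto(\phi_n')$ has Lipschitz constant at most $1/3$. Its unique fixed point is $(r_n)$.

The statement about cells follows from (4). By (2) and (3), the maps $x\mapsto1-r_n(1-x)$ also satisfy (4), so uniqueness gives the first identity in (5). For $x=e_{n+1,a}(t)$ in a cell contained in $C$, equations (2)–(4) give
$$r_n(\tfrac23-x)=r_n(e_{n+1,\,2N_{n+1}-1-a}(t))=e_{n,\,2N_n-1-\bar a}(r_{n+1}(t))=\tfrac23-r_n(x).$$
This is the second identity. ∎

In particular, each $r_n$ is onto and maps each of $L$, $C$, $R$ into itself.

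### The maps $f_n$

For $0\le a<N_n$ and $0\le b<3N_n$, define
$$m_n(a,b)=\max\{\sigma_n(a),\ b-2N_n\}\in\{0,\dots,N_n-1\}.$$
As $b$ increases, $m_n(a,b)$ first stays at $\sigma_n(a)$ and then climbs in unit steps to $N_n-1$. This climb will join up the definitions of $f_n$ on neighbouring cells.

The function $a\mapsto\lfloor a/q_n\rfloor$ is nondecreasing, so it commutes with taking maxima. Lemma 4(c) therefore gives
$$\overline{m_{n+1}(a,b)}=m_n(\bar a,\bar b).\tag{6}$$

**Lemma 6.** *There are maps $f_n\colon I\to I$ satisfying*
$$f_n(e_{n,a}(t))=e_{n,\,m_n(a,b)}(f_{n+1}(t))\qquad(0\le a<N_n,\ t\in I_{n,b}),\tag{L}$$
$$f_n(x)=\tfrac23-x\qquad(x\in C),\tag{C}$$
$$f_n(e_{n,a}(t))=r_n(t)\qquad(2N_n\le a<3N_n,\ t\in I).\tag{R}$$

*Proof.* By (1), formula (R) defines a continuous map on $R$, with
$$f_n\Big(\frac v{3N_n}\Big)=\varepsilon(v)\qquad(2N_n\le v\le3N_n).\tag{7}$$
Its value at $2/3$ is $0$, in agreement with (C). Hence the sequences of maps satisfying (C) and (R) form a nonempty complete metric space.

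Let $(\phi_n)$ be such a sequence. Put $\phi_n'=\phi_n$ on $C\cup R$, and on $L$ put
$$\phi_n'(e_{n,a}(t))=e_{n,\,m_n(a,b)}(\phi_{n+1}(t))\qquad(0\le a<N_n,\ t\in I_{n,b}).$$
For each $n$, these are finitely many continuous formulas on closed intervals. We check that they agree at the three kinds of junction.

*Junctions inside a cell.* Fix $a$, and let $t=v/(3N_n)$ be the common endpoint of $I_{n,v-1}$ and $I_{n,v}$. There is nothing to check if $m_n(a,v-1)=m_n(a,v)$. Otherwise $w=v-2N_n$ exceeds $\sigma_n(a)$, and the two indices are $w-1$ and $w$. In that case $t=q_nv/(3N_{n+1})$ lies in $R$, so (7) gives
$$\phi_{n+1}(t)=\varepsilon(q_nv)=\varepsilon(w).$$
By (1), both formulas give $w/(3N_n)$.

*Cell endpoints with $t=1$.* Here $b=3N_n-1$, so $m_n(a,b)=N_n-1$. Also $\phi_{n+1}(1)=1$. The prescribed value is therefore $e_{n,N_n-1}(1)=1/3$, for every $a$. This also agrees with (C) at the point $1/3=e_{n,N_n-1}(1)$.

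*Cell endpoints with $t=0$.* A junction of this kind is a point $v/(3N_n)$ with $v$ even and $0<v<N_n$. The prescribed values are $e_{n,\sigma_n(v-1)}(\phi_{n+1}(0))$ and $e_{n,\sigma_n(v)}(\phi_{n+1}(0))$. They agree by Lemma 4(b).

So each $\phi_n'$ is well defined and continuous. The operator $(\phi_n)\mapsto(\phi_n')$ has Lipschitz constant at most $1/3$, and its fixed point is the required sequence. ∎

Define
$$g_n(x)=1-f_n(1-x),\qquad f=f_1,\qquad g=g_1 .$$
By (R), $f$ is onto, and hence so is $g$. From (2), (5), (C) and (R) we obtain
$$g_n(e_{n,a}(t))=r_n(t)\quad(0\le a<N_n),\qquad g_n(x)=\tfrac43-x\quad(x\in C).\tag{8}$$
From (L), (C) and reflection we obtain
$$f(L\cup C)\subset L,\qquad g(C\cup R)\subset R.\tag{9}$$

## 3. The maps commute

**Lemma 7.** *For every $n$, we have $r_nf_{n+1}=f_nr_n$ and $r_ng_{n+1}=g_nr_n$.*

*Proof.* Put $\delta_n=\|r_nf_{n+1}-f_nr_n\|_\infty\le1$. Let $x=e_{n+1,a}(t)$.

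If $I_{n+1,a}\subset R$, then (R) and (4) give
$$r_nf_{n+1}(x)=r_nr_{n+1}(t)=f_n\big(e_{n,\bar a}(r_{n+1}(t))\big)=f_nr_n(x).$$

If $I_{n+1,a}\subset C$, then $r_n(x)\in C$, and (C) and (5) give
$$r_nf_{n+1}(x)=r_n(\tfrac23-x)=\tfrac23-r_n(x)=f_nr_n(x).$$

Suppose that $I_{n+1,a}\subset L$. Choose $b$ with $t\in I_{n+1,b}$, and put $m=m_n(\bar a,\bar b)$. By (L), (4) and (6),
$$r_nf_{n+1}(x)=r_n\big(e_{n+1,\,m_{n+1}(a,b)}(f_{n+2}(t))\big)=e_{n,m}\big(r_{n+1}f_{n+2}(t)\big).$$
By Lemma 5, $r_{n+1}(t)\in I_{n+1,b}\subset I_{n,\bar b}$. So (4) and (L) give
$$f_nr_n(x)=f_n\big(e_{n,\bar a}(r_{n+1}(t))\big)=e_{n,m}\big(f_{n+1}r_{n+1}(t)\big).$$
These two values differ by at most $\delta_{n+1}/3$.

Thus $\delta_n\le\delta_{n+1}/3$ for all $n$. Iterating gives $\delta_n\le3^{-j}$ for all $j$, so $\delta_n=0$. The identity for $g_n$ follows by conjugating with $x\mapsto1-x$, which commutes with $r_n$ by (5). ∎

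**Proposition 8.** *$fg=gf$.*

*Proof.* Let $x\in L$, and write $x=e_{1,a}(t)$ with $a<N_1$. By (L), $f(x)=e_{1,m}(f_2(t))$ for some $m<N_1$. By (8) and Lemma 7,
$$gf(x)=r_1f_2(t)=f_1r_1(t)=fg(x).$$
The reflection $x\mapsto 1-x$ exchanges $L$ with $R$ and conjugates $f$ to $g$. So the maps also commute on $R$.

Let $x\in C$, and write $x=e_{1,a}(t)$ with $N_1\le a<2N_1$. By (2), (C) and (8),
$$f(x)=e_{1,\,2N_1-1-a}(t),\qquad g(x)=e_{1,\,4N_1-1-a}(t).$$
The first of these cells lies in $L$ and the second in $R$. By (8) and (R), $gf(x)=r_1(t)=fg(x)$. ∎

## 4. Finite invariant sets

**Proposition 9.** *A nonempty finite set invariant under $f$ and $g$ has at least $2^{k_n}$ points, for every $n$.*

*Proof.* It suffices to consider such a set $O$ that is minimal under inclusion. Since the maps commute, $f(O)$ and $g(O)$ are invariant subsets of $O$. So $f$ and $g$ permute $O$.

*Step 1: we may assume that $O\subset[0,\frac13)$.* By (9), $f$ maps $O\cap(L\cup C)$ injectively into its subset $O\cap L$. Hence $O$ misses $(\frac13,\frac23]$, and $f$ permutes $O\cap L$. In the same way, $O$ misses $[\frac13,\frac23)$, and $g$ permutes $O\cap R$.

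So $O$ misses $C$, and both permutations preserve its partition into $O\cap L$ and $O\cap R$. By minimality, one of these parts is empty. Reflecting if necessary, we may assume that $O\subset[0,\frac13)$.

*Step 2: points of $O$ have addresses that use only cells in $L$.* Fix $x\in O$. Choose successively indices $a_n$ and points $t_n\in I$ with
$$t_1=x,\qquad t_n=e_{n,a_n}(t_{n+1}).$$
We claim that, for every $n$,
$$g^{n-1}(x)=r_1\cdots r_{n-1}(t_n)\qquad\text{and}\qquad a_n<N_n .$$

The identity is trivial for $n=1$. Suppose that it holds for $n$. Each $r_i$ preserves $C\cup R$, and $g^{n-1}(x)<1/3$. Therefore $t_n<1/3$, and so $a_n<N_n$. By Lemma 7 and (8),
$$g^n(x)=g_1r_1\cdots r_{n-1}(t_n)=r_1\cdots r_{n-1}g_n(t_n)=r_1\cdots r_n(t_{n+1}).$$
This proves the claim.

*Step 3: $f$ acts on such addresses letter by letter.* Let $\mathbf b=(b_n)$ be a sequence with $0\le b_n<N_n$. Define $[\mathbf b]_n$ to be the unique point of
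$$\bigcap_{p\ge n}e_{n,b_n}\cdots e_{p,b_p}(I).$$
Then $[\mathbf b]_n=e_{n,b_n}([\mathbf b]_{n+1})$. The point $[\mathbf b]_{n+1}$ lies in $L$, so (L) gives
$$f_n([\mathbf b]_n)=e_{n,\sigma_n(b_n)}\big(f_{n+1}([\mathbf b]_{n+1})\big).$$
Applying this for $n=1,2,\dots$ shows that $f([\mathbf b]_1)=[(\sigma_n(b_n))_n]_1$. By Step 2, $x=[(a_n)_n]_1$. Hence
$$f^j(x)=\big[(\sigma_n^j(a_n))_n\big]_1\qquad(j\ge1).$$

For $j\ge1$, all indices $\sigma_n^j(a_n)$ lie in $D_n$ and so are even. Cells of the same level with distinct even indices are disjoint. Thus distinct sequences of even indices represent distinct points.

Fix $n$. By Lemma 4(a), the indices $\sigma_n^j(a_n)$ with $1\le j\le2^{k_n}$ are distinct. So the corresponding points $f^j(x)\in O$ are distinct. ∎

## 5. Proofs of Theorem 1 and Corollary 2

Put $\lambda_0=1$ and $\lambda_p=\prod_{i=1}^p(3N_i)^{-1}$.

**Lemma 10.** *If $p\ge0$ and $\lambda_{p+2}<|x-y|\le\lambda_{p+1}$, then*
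$$|f(x)-f(y)|\le18N_{p+2}^2\,|x-y|.$$

*Proof.* Call a set $e_{n,a_n}\cdots e_{p,a_p}(I)$ an *$(n,p)$-cylinder*. For $p=n-1$ this means $I$. We show, by induction on $p-n\ge-1$, that $f_n$ maps each $(n,p+1)$-cylinder into an $(n,p)$-cylinder.

The case $p=n-1$ is trivial. For $p\ge n$, write the given cylinder as $e_{n,a}(Z)$, where $Z$ is an $(n+1,p+1)$-cylinder.

- If $I_{n,a}\subset R$, its image is $r_n(Z)$. This lies in an $(n,p)$-cylinder by repeated use of (4).
- If $I_{n,a}\subset C$, its image is another $(n,p+1)$-cylinder, by (2).
- If $I_{n,a}\subset L$, note that $Z$ lies in a single cell $I_{n,b}$. The image is $e_{n,m_n(a,b)}(f_{n+1}(Z))$, and the induction hypothesis applies.

The $(1,p)$-cylinders are the consecutive intervals of length $\lambda_p$ that tile $I$. So $x$ and $y$ lie in equal or adjacent $(1,p+1)$-cylinders. Therefore
$$|f(x)-f(y)|\le2\lambda_p=18N_{p+1}N_{p+2}\lambda_{p+2}\le18N_{p+2}^2|x-y|.\qquad∎$$

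**Proof of Theorem 1.** For $p\ge0$ let
$$c_p=\inf\{\omega(t)/t:\ 0<t\le3^{-p-1}\}.$$
These numbers are positive and nondecreasing, and they tend to infinity. Put $k_1=0$, and let $k_{p+2}$ be the largest integer $k$ with $9^k\le c_p/c_0$. Then $(k_n)$ is nondecreasing and tends to infinity.

Proposition 8 gives part 1. By Proposition 9 there is no nonempty finite invariant set. A common periodic point $x$ would give such a set, namely $\{f^ig^j(x):i,j\ge0\}$. This proves part 2.

Let $d=|x-y|>0$. If $d\le\lambda_1=1/3$, choose $p$ with $\lambda_{p+2}<d\le\lambda_{p+1}$. Then $d\le3^{-p-1}$, and Lemma 10 gives
$$|f(x)-f(y)|\le\frac{18c_p}{c_0}\,d\le\frac{18}{c_0}\,\omega(d).$$
If $d>1/3$, then $|f(x)-f(y)|\le1\le\omega(d)/\omega(1/3)$. This proves part 3. ∎

If we take $k_n=k$ for all $n$ instead, then Lemma 10 shows that $f$ and $g$ are Lipschitz. By Proposition 9, every nonempty invariant set then has at least $2^k$ points, as claimed in the introduction.

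**Proof of Corollary 2.** Let $f,g$ be as in Theorem 1.

(1) We use two facts about a minimal action of an abelian semigroup on a compact Hausdorff space. If the space has an isolated point, it is finite [6, Lemma 5]. If it has a free interval, it is a finite union of circles [6, Theorem A].

A minimal set of $f,g$ is an infinite subset of $I$. By these facts it has no isolated point and contains no interval, so it is a Cantor set.

Now identify an arc in the given space $X$ with $I$. Tietze's theorem gives a retraction $\rho\colon X\to I$. The self-maps $f\rho$ and $g\rho$ of $X$ commute. If $M$ is one of their minimal sets, then $f\rho(M)$ is a nonempty closed invariant subset of $M$. So $M=f\rho(M)\subset I$, and $M$ is a minimal set of $f,g$.

(2) The inverse limit
$$Y=\{(x_0,x_1,\dots):\ x_i\in I,\ fg(x_{i+1})=x_i\}$$
is a chainable continuum. Applying $f$ and $g$ coordinatewise gives commuting maps $F,G\colon Y\to Y$. Their product is the shift homeomorphism of $Y$, so both are homeomorphisms. A finite orbit of the resulting $\mathbb Z^2$-action would project to a nonempty finite subset of $I$ invariant under $f$ and $g$. ∎

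## 6. A minimal set that is not a cantoroid

This section is independent of Sections 2–5. Let $\mathbb N_0=\{0,1,2,\dots\}$, and order $\mathbb N_0^2$ coordinatewise.

**Lemma 11.** *Let $K$ be a nonempty compact metric space. The two coordinate shifts of $K^{\mathbb N_0^2}$ have a minimal set $\Omega$ that is closed under arbitrary changes of the symbol at the origin.*

*Proof.* We define squares $Q_k=\{0,\dots,\ell_k-1\}^2$ and nonempty compact sets $B_k\subset K^{Q_k}$. The members of $B_k$, and their translates, are called *$k$-blocks*. Start with $\ell_0=1$ and $B_0=K$.

Suppose that $B_k$ is given. The set of $2\times2$ arrays of $k$-blocks is compact, so it has a finite $2^{-k}$-net in the supremum metric. Choose a square array $P_k$ of $k$-blocks that contains every member of this net. Let $\ell_{k+1}$ be twice the side length of $P_k$. Let $B_{k+1}$ consist of all arrays of $k$-blocks on $Q_{k+1}$ in which *the upper left quarter or the lower right quarter equals $P_k$*.

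Let $\Omega_k$ be the set of configurations $s\mapsto z(s+v)$, where $z$ is an infinite array of $k$-blocks on $\mathbb N_0^2$ and $v\in\mathbb N_0^2$. We may always take $v\in Q_k$. The sets $\Omega_k$ are nonempty, compact, shift invariant and decreasing. Put $\Omega=\bigcap_k\Omega_k$.

Let $x,y\in\Omega$. The pattern $y|_{Q_k}$ occurs in a $2\times2$ array of $k$-blocks, so it occurs in $P_k$ up to an error of $2^{-k}$. The configuration $x$ contains a whole $(k+1)$-block, and hence contains $P_k$. Since $\ell_k\to\infty$, the point $y$ lies in the orbit closure of $x$. So $\Omega$ is minimal.

Next we prove the following statement by induction on $k$.

> For $B\in B_k$, $s\in Q_k$ and $c\in K$, there is $B'\in B_k$ with $B'(s)=c$ and with $B'(t)=B(t)$ for all $t\in Q_k$ such that $t\ge s$ and $t\ne s$.

This is trivial for $k=0$. Given a $(k+1)$-block, first apply the induction hypothesis to its $k$-block containing $s$. Then proceed according to the position of $s$.

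- If $s$ is in the upper left quarter, overwrite the lower right quarter with $P_k$. That quarter contains no $t\ge s$.
- If $s$ is in the lower right quarter, overwrite the upper left quarter in the same way.
- Otherwise neither of these two quarters has changed, and nothing more is needed.

In each case the result is a $(k+1)$-block with the required properties.

Applying the statement with $s=v$ shows that each $\Omega_k$ is closed under changes of the symbol at the origin. Hence so is $\Omega$. ∎

**Proof of Theorem 3.** We first realize the two shifts by interval maps, using Peano's coding [12]. Put
$$e_0(t)=\frac t3,\qquad e_1(t)=\frac{2-t}3,\qquad e_2(t)=\frac{2+t}3 .$$
For a sequence $d=(d_n)_{n\ge1}$ in $\{0,1,2\}$, let $\pi(d)$ be the point of $\bigcap_ne_{d_1}\cdots e_{d_n}(I)$. Then $\pi$ is a quotient map onto $I$. Two distinct sequences have the same image exactly when they form a pair
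$$\{w\,0\,222\cdots,\ w\,1\,222\cdots\}\qquad\text{or}\qquad\{w\,1\,000\cdots,\ w\,2\,000\cdots\},$$
where $w$ is a finite word.

The operation $(d_n)_n\mapsto(d_{mn})_n$ sends such a pair to another such pair or to a single sequence. It therefore induces a map $p_m\colon I\to I$, and $p_2p_3=p_6=p_3p_2$.

Let $E$ be the set of positive integers coprime to $6$, and let $K=\{0,2\}^E$. Each positive integer is uniquely of the form $2^i3^jc$ with $c\in E$. So $\pi$ identifies $K^{\mathbb N_0^2}$ with the middle-third Cantor set $\Gamma$, and it identifies the two shifts with $p_2|_\Gamma$ and $p_3|_\Gamma$.

By Lemma 11, the maps $p_2,p_3$ have a minimal set $\Omega\subset\Gamma$ in which the digits $d_c\in\{0,2\}$, for $c\in E$, can be changed freely. Such changes do not affect $p_2(x)$ or $p_3(x)$.

Enumerate $E\setminus\{1\}$ as $c_1<c_2<\cdots$. Define
$$u(x)=x\quad(x\in R),\qquad u(x)=\frac13\sum_{i\ge1}\frac{d_{c_i}}{2^{i+1}}\quad(x\in\Gamma\cap L),$$
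where $d$ is the address of $x$ with digits in $\{0,2\}$. By Tietze's theorem, $u$ extends to a map $I\to I$ with $u([0,\frac23])\subset[0,\frac23]$. Put
$$\alpha=(p_2,p_3,u)\colon I\to\mathbb R^3,\qquad X=\alpha(I),\qquad M=\alpha(\Omega).$$
Then $X$ is a Peano continuum.

Define $F,G\colon X\to X$ by $F(y)=\alpha(y_1)$ and $G(y)=\alpha(y_2)$. We have $F\alpha=\alpha p_2$ and $G\alpha=\alpha p_3$. Hence $F$ and $G$ commute, and $M$ is a minimal set for them.

The open subset $J=\{y\in X:\frac23<y_3<1\}$ of $X$ is the homeomorphic image of $(\frac23,1)$ under $\alpha$. So it is a free interval. Choosing $d_1=2$, $d_5=0$, $d_7=2$ gives a point of $\Omega\cap(\frac23,1)$. Thus $M\cap J$ is nonempty. It is also totally disconnected and open in $M$, so $M$ is not a finite union of circles.

Finally, consider
$$U=\{y\in M:\ y_3<\tfrac12\}=\alpha(\Omega\cap L).$$
This set is open in $M$, and it is nonempty because we can choose $d_1=0$. For $y\in U$, varying the digits $d_{c_i}$ shows that $U$ contains the whole segment $\{(y_1,y_2)\}\times[0,\frac13]$, which passes through $y$.

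So $M$ is infinite and falls under the third case of the trichotomy. No point of the nonempty open set $U$ is a component of $M$. Hence $M$ is not a cantoroid. ∎
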